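\documentclass[11pt,reqno]{amsart}
\usepackage{amsthm,amsmath,amsfonts,amssymb,hyperref}

\def\R{\mathbb{R}}
\def\cA{\mathcal{A}}
\def\cG{\mathcal{G}}
\def\cM{\mathcal{M}}
\def\la{\lambda}
\def\eps{\varepsilon}
\def\dist{\operatorname{dist}}

\newtheorem*{MainOne}{Main Theorem 1}
\newtheorem*{MainTwo}{Main Theorem 2}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Blow-up of wave maps by short pulses]{Blow-up of Wave Maps into Non-positively Curved Targets by a Cascade of Short Pulses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let the target of the wave map equation on $\R^{d+1}$, $d\geq 801$, be a closed manifold of non-positive sectional curvature. We prove that all smooth data lead to global smooth solutions if and only if the target is flat. In particular, every closed negatively curved manifold admits finite time blow-up. No symmetry of the target is assumed.

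The singularity is not self-similar. It is the accumulation point of infinitely many incoming short pulses. Each pulse is initially smaller than any power of its width, and is amplified by the outgoing wave of the pulse before it.
\end{abstract}
\maketitle

\section{Introduction}

A wave map from $\R^{d+1}$ into a Riemannian manifold is a solution of the system
\begin{equation}\label{WM}
 \Box\varphi^a=-\Gamma^a_{bc}(\varphi)\,Q_0(\nabla\varphi^b,\nabla\varphi^c),
\end{equation}
where $Q_0$ is the null form given by the Minkowski metric. We call the target \emph{globally regular in dimension $d$} if all smooth Cauchy data which are trivial outside a compact set (a constant map with zero velocity) give a smooth solution on $\R^{d+1}$. This paper determines, for large $d$, which closed manifolds of non-positive curvature are globally regular.

\subsection{Earlier Results}
For small data on $\R^{3+1}$, the null condition gives global existence, by Christodoulou \cite{Ch-86} and Klainerman \cite{K-86}. Wang and Yu \cite{WY} adapted the short pulse method of \cite{Ch-09} to null form equations and obtained global solutions of arbitrarily large energy. Further large data regimes were found by Yang \cite{Y} and by Miao, Pei and Yu \cite{MPY}. For wave maps, Sideris \cite{Si} had proved the stability of large solutions with values in a geodesic. In all these works the data have a special form. One would like to know whether such a restriction is needed when the nonlinearity also has a favorable sign.

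For \eqref{WM} the favorable sign is non-positive curvature, and it does suffice when $d=2$. This is due to Krieger and Schlag \cite{KS} and Tao \cite{T-WM} for hyperbolic targets. By Sterbenz and Tataru \cite{ST}, every closed non-positively curved manifold is globally regular in dimension two. For $d\geq3$ the equation is energy supercritical, and Shatah \cite{Sh} found self-similar blow-up for the sphere. Self-similar blow-up for certain negatively curved targets was found by Cazenave, Shatah and Tahvildar-Zadeh \cite{CST} for $d=7$, by Donninger and Glogi\'c \cite{DG} for $d\geq8$, and recently by Wei \cite{W} for $d=6$. These three papers are the closest to ours. Their targets are rotationally symmetric, with metrics chosen so that the resulting ordinary differential equation has a smooth solution. The blow-up theorems for defocusing power nonlinearities in \cite{MRRS,SWZ,CIP} also start from self-similar profiles. We know of no earlier blow-up theorem, in any dimension, which applies to an arbitrary negatively curved metric.

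\subsection{Main Results}

\begin{MainOne}
Let $d\geq801$. A closed connected Riemannian manifold of non-positive sectional curvature is globally regular in dimension $d$ if and only if it is flat.
\end{MainOne}

The construction takes place in a simply connected target. Let $N$ be complete, simply connected and non-positively curved, of dimension $m\geq2$, and suppose that its curvature tensor $R$ and each of its covariant derivatives are bounded. We call $N$ \emph{admissible} if there are a number $\ell\geq1$ and a non-empty set $\cG$ of unit speed geodesic rays such that, for all $c\in\cG$ and $s\geq0$:
\begin{itemize}
\item[(A1)] $-\int_s^{s+\ell}\langle R(V,\dot c)\dot c,V\rangle\geq\ell^{-1}|V|^2$ for every parallel field $V\perp\dot c$;
\item[(A2)] for each $\vartheta\in\{\frac\pi4,\frac\pi2\}$, some ray of $\cG$ starts at a point of $c([s,s+\ell])$ and makes the angle $\vartheta$ with $\dot c$ there.
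\end{itemize}
If the sectional curvature has a negative upper bound, one can take for $\cG$ the set of all rays. Thus hyperbolic spaces and the universal covers of closed negatively curved manifolds are admissible.

\begin{MainTwo}
Let $N$ be admissible and $d=801$. There is a spherically symmetric wave map
\[
 \varphi:\{(t,x):\ t+|x|\leq0\}\setminus\{(0,0)\}\longrightarrow N,
\]
smooth up to the boundary cone and constant for $t+|x|\leq-1$, such that
\begin{equation}\label{rate}
 \limsup_{t\to0^-}\ |t|^2\,|\partial_t\varphi(t,0)|=\infty .
\end{equation}
\end{MainTwo}

\begin{remark}
The rate \eqref{rate} exceeds the self-similar rate $|t|^{-1}$. The number $801$ comes from exponents chosen to be easy to check and is far from optimal. The proof does, however, rely on the strong focusing of spherical waves in high dimensions. It gives no information on $\R^{3+1}$.
\end{remark}

\subsection{Comments on the Proof}
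Put $u=\frac12(t-r)$ and $v=\frac12(t+r)$. A spherically symmetric wave map is determined by the curve $\gamma$ which it traces on the axis $r=0$, and every smooth curve occurs. We choose a curve which is singular at $t=0$ and solve outwards in $r$. The problem is to prevent the singularity from appearing on the backward cone $v=0$.

The curve is a broken geodesic, run through in faster and faster steps. Traced into the past, each step produces an incoming short pulse in a thin slab $-\delta\leq v\leq0$, as in \cite{Ch-09,WY}. The pulse crosses the outgoing waves of the earlier steps, where its profile obeys approximately
\begin{equation}\label{intro model}
 \partial_u\partial_vp=\cM(u)\,p,\qquad \cM\geq0 .
\end{equation}
The sign of $\cM$ comes from the sign of the curvature. Towards the future, \eqref{intro model} is exponentially unstable. Towards the past, it shifts a wave of frequency $\omega$ to larger $v$ by about $\omega^{-2}\int\cM\,du$. If the shift exceeds $\delta$, the pulse leaves the cone.

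There are two difficulties. First, $\cM$ vanishes in the direction of the geodesic, and the nonlinearity generates a wave in that direction. This wave has to be cancelled to infinite order. We cannot correct $\gamma$ during a step, since a long geodesic step reacts exponentially to perturbations. We use instead a weak \emph{precursor}, emitted before the step and shifted into place by \eqref{intro model}. For this we need outgoing waves along two different geodesics. Second, the wave of one of these two steps must cross that of the other in a regime which is not perturbative. We control this crossing by an exact inequality for lengths. The proof has three parts.
\begin{itemize}
\item Step 1. We study one \emph{packet}, which is a motion along two geodesics meeting at the angle $\frac\pi4$ (Sections \ref{sec data} and \ref{sec apriori}).
\item Step 2. We let a second, much shorter packet follow at a right angle. We choose its precursor so that the first packet absorbs the combined incoming wave to infinite order (Sections \ref{sec precursor} and \ref{sec cancel}).
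\item Step 3. We repeat Step 2 infinitely often and pass to the limit (Section \ref{sec limit}).
\end{itemize}

Some ideas come from elsewhere. Instabilities of the type \eqref{intro model} near large solutions of null form systems were studied by Anderson and Zbarsky \cite{AZ}. The advance of wave packets in an unstable medium is discussed by Aharonov, Komar and Susskind \cite{AKS}. Singularities built from infinitely many stages, each of which triggers the next, appear in work of Tao \cite{T-NS} and of C\'ordoba and Mart\'inez-Zoroa \cite{CM} on fluid equations. Our pointwise bounds are radial versions of the transport identities for wave maps on $\R^{1+1}$, see Gu \cite{Gu}.

\section{Preliminaries}

\subsection{Radial Wave Maps}
Until Section \ref{sec last}, $N$ is admissible, all maps are spherically symmetric, and
\[
 d=2\nu+1,\qquad \nu=400 .
\]
We have $r=v-u$. With $X=\partial_v\varphi$ and $Y=\partial_u\varphi$, equation \eqref{WM} becomes
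\begin{equation}\label{radial}
 D_uX=D_vY=\frac\nu r(X-Y).
\end{equation}
The \emph{axis curve} is $\gamma(s)=\varphi|_{u=v=s}$, and $X=Y=\frac12\dot\gamma$ on the axis. The linear wave with axis values $F$ is
\begin{equation}\label{linear}
 w(u,v)=\kappa\int_0^1F(u+zr)\,z^{\nu-1}(1-z)^{\nu-1}dz,
\end{equation}
where $\kappa$ normalizes the weight. The derivatives $\partial_vw$ and $\partial_uw$ are obtained by replacing $F$ with $zF'$ and $(1-z)F'$. If $c$ is a geodesic, then $c(w)$ is a wave map.

\begin{lemma}\label{axis}
Let $\gamma:\R\to N$ be smooth with $\dot\gamma$ compactly supported. There is a unique smooth radial wave map on $\R^{d+1}$ with axis curve $\gamma$. Its restriction to $\{u_0\leq u\leq v\leq v_0\}$ depends only on $\gamma|_{[u_0,v_0]}$. Moreover:
\begin{itemize}
\item[(a)] For $u_0\leq0$, on $\{u\leq u_0,\ v\leq0\}$ we have
\[
 |X|,|Y|\leq\max\Big(\sup_{s\leq u_0}|\dot\gamma(s)|,\ \sup_{u_0\leq v\leq0}|X(u_0,v)|\Big).
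\]
\item[(b)] If $\Lambda\geq2$ and $|D^k\dot\gamma|\leq C_k\Lambda^{k+1}$ for all $k$, then the covariant derivatives of $X,Y$ of order $k$ are bounded by $(\Lambda(1+r))^{C_k'}$. The constants $C_k'$ depend only on $N$ and the sequence $(C_j)$.
\end{itemize}
\end{lemma}
\begin{proof}
Near a point of the axis we use normal coordinates, cut off $\gamma$, and take $r$ as the evolution variable. The equation is
\[
 \phi_{rr}+\tfrac{2\nu}r\phi_r-\phi_{tt}=G(\phi):=\Gamma(\phi)(\partial_u\phi,\partial_v\phi).
\]
The singular term is a damping term. Hence, for $0\leq r'\leq r$,
\begin{equation}\label{sideways}
 \|\partial\phi(r)\|_{H^k(dt)}\leq\|\partial\phi(r')\|_{H^k(dt)}+\int_{r'}^r\|G\|_{H^k(dt)} .
\end{equation}
Picard iteration starting from \eqref{linear} gives a solution for $r\leq r_0$ which lies in every $H^k(dt)$. The local form of \eqref{sideways} gives uniqueness and the domain of dependence. Elliptic regularity for $\triangle_x\phi=\phi_{tt}+G(\phi)$ and its $t$-derivatives gives smoothness at $x=0$. For $r\geq r_0$ we have a semi-linear system in $1+1$ dimensions, whose solution continues as long as $X$ and $Y$ are bounded.

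By \eqref{radial}, $\frac{d}{dr}(r^\nu|X|)\leq\nu r^{\nu-1}|Y|$ along $v=\text{const}$, and $\frac{d}{dr}(r^\nu|Y|)\leq\nu r^{\nu-1}|X|$ along $u=\text{const}$. So a strict common upper bound for $|X|$ and $|Y|$ persists as $r$ increases. This proves global existence and (a).

For (b), rescale so that $\Lambda=1$. Then $r_0$ and the bounds for $r\leq r_0$ are uniform. Differentiating \eqref{radial}, and using it to eliminate $D_vY$, we find that $D_uD_v^kX-\frac\nu rD_v^kX$ is a polynomial in $r^{-1}$, $Y$ and $D_v^jX$ with $j<k$, with bounded coefficients. Integration along $v=\text{const}$ and induction on $k$ bound $D_v^kX$ by a power of $1+r$. The same argument applies to $D_u^kY$, and \eqref{radial} gives the mixed derivatives.
\end{proof}

\subsection{The Equations in a Frame}
We use an orthonormal frame which is parallel along the axis and along each ray $u=\text{const}$. Then $X,Y$ take values in $\R^m$, $D_v=\partial_v$, and $D_u=\partial_u+\cA$, where $\cA$ is antisymmetric and vanishes on the axis. We write $R$ also for the components of the curvature tensor. With $P=r^\nu X$,
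\begin{equation}\label{frame}
 \partial_uP=-\nu r^{\nu-1}Y-\cA P,\qquad \partial_v(r^\nu Y)=\frac\nu rP,\qquad \partial_v\cA=R(X,Y).
\end{equation}
Suppose that two solutions and their frames agree for $v\leq-\delta$. Write $Z^{12}=Z^1-Z^2$ for any quantity $Z$, and put $p=P^{12}$ and $If(v)=\int_{-\delta}^vf$. For $u<-\delta\leq v$,
\begin{equation}\label{difference}
\begin{split}
 \partial_up&=-\tfrac\nu rI\big(\tfrac\nu rp\big)-\cA^1p-\cA^{12}P^2,\qquad Y^{12}=r^{-\nu}I\big(\tfrac\nu rp\big),\\
 \cA^{12}&=I\big[R^1(X^{12},Y^1)+R^1(X^2,Y^{12})+R^{12}(X^2,Y^2)\big].
\end{split}
\end{equation}
For fixed $u$, the map and its frame solve an ordinary differential equation in $v$ driven by $X$. So, as long as $I(|X^1|+|X^2|)\leq1$, Gronwall's inequality gives
\begin{equation}\label{develop}
 \dist(\varphi^1,\varphi^2)+|(\nabla^jR)^{12}|\leq C_j\,I|X^{12}| .
\end{equation}

\subsection{A Length Inequality}
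Let $\mathcal D=[u_1,u_2]\times[v_1,v_2]$ lie in $r>0$. The corners $(u_1,v_1)$ and $(u_2,v_2)$ are joined by the \emph{inner path}, along $v=v_1$ and $u=u_2$, and by the \emph{outer path}, along the other two sides.

\begin{lemma}\label{length}
Let $L_{\rm in}$ and $L_{\rm out}$ be the lengths of the images of these paths under $\varphi$. Let $\alpha$ be the angle between $X$ and $Y$, with $\alpha=0$ if one of them vanishes. Then
\[
 L_{\rm in}-L_{\rm out}=\iint_{\mathcal D}\frac\nu r\,(|X|+|Y|)(1-\cos\alpha)\,du\,dv\geq0 .
\]
\end{lemma}
\begin{proof}
The functions $|X|$ and $|Y|$ are Lipschitz, and the left side is $\iint(\partial_u|X|-\partial_v|Y|)$. Where $X,Y\neq0$, \eqref{radial} gives
\[
 \partial_u|X|=\tfrac\nu r(|X|-|Y|\cos\alpha),\qquad \partial_v|Y|=\tfrac\nu r(|X|\cos\alpha-|Y|).
\]
Almost everywhere on $\{X=0\}$ we have $D_uX=0$. There $Y=0$, and both integrands vanish. The set $\{Y=0\}$ is treated in the same way.
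\end{proof}

\subsection{Conventions and Norms}
Everything below depends on an index $n$, and
\[
 \la=\la_n=2^{4^n},\qquad\text{so that}\quad\la_{n+1}=\la^4 .
\]
We write $A\lesssim B$ if $A\leq CB$ for all sufficiently large $n$, with $C$ independent of $n$. The constant and the threshold for $n$ may depend on fixed indices, such as the number of derivatives. Limits refer to $n\to\infty$. A quantity is \emph{negligible} if it is $\lesssim\la^{-K}$ for every $K$. We often use the following consequence of interpolation, on an interval or rectangle with sides at least $\la^{-C}$: if a function is negligible in $L^1$ and each of its derivatives is bounded by a power of $\la$, then it is negligible in every $C^k$.

Given a width $\delta$ and a frequency $\omega\geq\delta^{-1}$, we put, for functions of $v\in[-\delta,0]$,
\[
 |f|_k=\max_{j\leq k}\omega^{-j}\|\partial_v^jf\|_{L^\infty},\qquad
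 \|f\|_k^2=\sum_{j\leq k}\omega^{1-2j}\|\partial_v^jf\|_{L^2}^2 .
\]
These are the $C^k$ and $H^k$ norms in the variable $\omega v$. The second is an algebra norm for $k\geq1$, and
\begin{equation}\label{norms}
\begin{gathered}
 |f|_k\lesssim\|f\|_{k+1},\qquad \|f\|_k\lesssim(\omega\delta)^{1/2}|f|_k,\\
 \|fg\|_k\lesssim|f|_k\|g\|_k,\qquad |If|_k+\|If\|_k\lesssim\delta\|f\|_k .
\end{gathered}
\end{equation}
The line $v=-\delta$ is the \emph{front} of the slab $-\delta\leq v\leq0$. A smooth function is \emph{flat} if it vanishes to infinite order there.

\section{The Data on the Axis}\label{sec data}

By (A2), we can choose inductively rays $c_n,b_n\in\cG$ and lengths
\[
 L_{1,n}=\la^{217}+O(1),\qquad L_{2,n}=\la^{207}+O(1),
\]
such that $b_n$ starts at $c_n(L_{1,n}+\la^{3/5})$ at the angle $\frac\pi4$ to $c_n$, and $c_{n+1}$ starts at $o_n=b_n(L_{2,n})$ at the angle $\frac\pi2$ to $b_n$. Fix a smooth non-decreasing function $\chi$ with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. Put
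\[
 F_1(s)=L_{1,n}\,\chi(s+5)+\la^{3/5}\chi(s+2),\qquad F_2(s)=L_{2,n}\,\chi(\la s+2).
\]
The $n$-th \emph{packet} is the smooth curve
\begin{equation}\label{packet}
 \beta_n(s)=
 \begin{cases}
 c_n(F_1(s)),& s\leq-\frac12,\\
 b_n(F_2(s)),& s\geq-\frac12 .
 \end{cases}
\end{equation}
It makes a long step and a shorter step along $c_n$, and then a fast step along $b_n$. It equals $o_n$ for $s\geq-1/\la$. We denote by $e_1,e_2\in\R^m$ the components of $\dot c_n,\dot b_n$ in the frame.

Let $w_1,w_2$ be the linear waves \eqref{linear} with axis values $F_1,F_2$, and let $\partial$ stand for either $\partial_u$ or $\partial_v$. Then $\partial w_i\geq0$. For $v\leq0$, \eqref{linear} gives the upper bounds
\begin{equation}\label{upper}
\begin{aligned}
 |\partial_v^k\partial w_1|&\lesssim\la^{217}(1+|u|)^{-\nu},&
 |\partial_v^k\partial w_1|&\lesssim\la^{3/5}\quad\text{if }u\geq-4,\\
 |\partial_v^k\partial w_2|&\lesssim\la^{208+k}(1+\la|u|)^{-\nu}.
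\end{aligned}
\end{equation}
The decay holds because $F_1'(u+zr)\neq0$ forces $1-z\leq5/r$, and $F_2'(u+zr)\neq0$ forces $1-z\leq2/(\la r)$. The same formula gives the lower bounds
\begin{equation}\label{lower}
\begin{aligned}
 \partial w_1&\gtrsim\la^{217}&&\text{on }[-7,-6]\times[-\tfrac12,0],\\
 \partial w_1&\gtrsim\la^{3/5}&&\text{on }[-4,-3]\times[-\tfrac12,0],\\
 \partial w_2&\gtrsim\la^{208}&&\text{on }[-\tfrac4\la,-\tfrac3\la]\times[-\tfrac1{2\la},0].
\end{aligned}
\end{equation}

\section{A priori Estimates in Thin Slabs}\label{sec apriori}

\subsection{The Model Equation}
Let $\cM(u)$ be a piecewise continuous family of non-negative symmetric matrices. For $u\leq u'$, let $U(u,u')$ be the propagator from $u'$ to $u$ of
\begin{equation}\label{model}
 \partial_up=\cM(u)\,Ip .
\end{equation}
It preserves flat functions and commutes with $\partial_v$ on them. Since
\[
 \frac d{du}\int|p|^2dv=\langle\cM Ip,Ip\rangle\big|_{v=0}\geq0,
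\]
it does not increase any of the norms $\|\cdot\|_k$ of a flat function.

Let $e$ be a unit vector. We say that an interval has \emph{strength $M$ with respect to $e$} if $\cM e=0$ on it, and it contains non-overlapping subintervals $J_i$ for which the numbers $\mu_i=\int_{J_i}|\cM|\,du$ satisfy
\[
 \int_{J_i}\cM\,du\gtrsim\mu_i\ \text{ on }e^\perp,\qquad \delta\max_i\mu_i\to0,\qquad \sum_i\mu_i\gtrsim M .
\]

\begin{lemma}\label{absorb}
If $[u,u']$ has strength $M$ with respect to $e$, then for flat $f$,
\[
 \|U(u,u')f-\langle f,e\rangle e\|_k\lesssim(\delta\omega^2/M)^{1/2}\|f\|_{k+1}.
\]
\end{lemma}
\begin{proof}
The component along $e$ does not move, so we may assume $f\perp e$. The solution $p$ with $p(u')=f$ satisfies
\[
 \frac d{du}\int|v|\,|\partial_vp|^2dv=\int|v|\,\partial_v\langle\cM p,p\rangle\,dv=\int\langle\cM p,p\rangle\,dv .
\]
Hence $\iint\langle\cM p,p\rangle\leq\delta\|\partial_vf\|_{L^2}^2$. Let $u_i$ be the right end of $J_i$. On $J_i$ we have $\|p-p(u_i)\|_{L^2}\leq\delta\mu_i\|p(u_i)\|_{L^2}$. So the contribution of $J_i$ to the double integral is $\gtrsim\mu_i\|p(u_i)\|_{L^2}^2\geq\mu_i\|p(u)\|_{L^2}^2$. This gives $M\|p(u)\|_{L^2}^2\lesssim\delta\|\partial_vf\|^2_{L^2}$. We apply it to each $\partial_v^jf$.
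\end{proof}

The next lemma produces a prescribed signal near $v=0$ from data which vanish near $v=0$.

\begin{lemma}\label{advance}
Suppose that $[u,u']$ has strength $M$ with respect to $e$, that $\int_u^{u'}|\cM|\lesssim M$, and that $\omega^{-1}\leq\delta_0\leq\delta/10$. Let $g\perp e$ be smooth on $[-\delta,0]$ and supported in $[-3\delta_0,0]$. There is a smooth $f$ supported in $(-\delta,-\delta_0)$ such that, for all $k$, $\|f\|_k\lesssim\|g\|_k$ and
\[
 \|U(u,u')f-g\|_k\lesssim\Big[\Big(\frac{\delta_0\omega^2}M\Big)^{1/2}+\frac{\delta_0+M\delta_0^2}\delta\Big]\|g\|_{k+1}.
\]
\end{lemma}
\begin{proof}
Extend $g$ to $\tilde g\in C^\infty(\R)$, orthogonal to $e$ and supported in $[-3\delta_0,\delta_0]$, with comparable norms $\|\cdot\|_k$ and $\int\tilde g=\int v\tilde g=0$. For this, use Seeley's extension \cite{Se} at the scale $\omega^{-1}$ and subtract two bumps of width comparable to $\delta_0$ in $v>0$.

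Let $S(\zeta)$ be the propagator from $u'$ to $u$ of $\partial_uy=\zeta^{-1}\cM y$. It is a contraction for $\operatorname{Re}\zeta>0$ and unitary for imaginary $\zeta\neq0$. Its inverse is a contraction for $\operatorname{Re}\zeta<0$. By the Laplace transform and the Paley--Wiener theorem, $U(u,u')$ acts on test functions supported in $v\geq-\delta$ as the Fourier multiplier $S(i\xi)$. In the same way, the function $h$ defined by $\hat h=S(i\xi)^{-1}\hat{\tilde g}$ vanishes for $v\geq\delta_0$, and is obtained from $\tilde g$ by solving $\partial_up=-\cM\int_v^{\delta_0}p$ from $u$ to $u'$.

The reflection $(u,v)\mapsto(-u,-v)$ turns the last equation into \eqref{model}. Lemma \ref{absorb}, on an interval of length $3\delta_0$, gives
\[
 \|h\|_{k;\,v\geq-2\delta_0}\lesssim(\delta_0\omega^2/M)^{1/2}\|g\|_{k+1}.
\]
By Duhamel's formula, $|\partial_\xi S(i\xi)^{-1}|\lesssim M\xi^{-2}$. The second primitive of $\tilde g$ is supported in $[-3\delta_0,\delta_0]$. Plancherel's theorem and Poincar\'e's inequality therefore give $\|v\,\partial_v^jh\|_{L^2}\lesssim(\delta_0+M\delta_0^2)\|\partial_v^j\tilde g\|_{L^2}$, so that
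\[
 \|h\|_{k;\,v\leq-\delta/2}\lesssim\delta^{-1}(\delta_0+M\delta_0^2)\|g\|_k .
\]
Let $f$ be $h$ times a cut-off which is supported in $(-\delta,-\delta_0)$ and equals $1$ on $[-\delta/2,-2\delta_0]$. The two displayed bounds control $\|f-h\|_k$ on $\R$. The unitary multiplier $S(i\xi)$ sends $h$ to $\tilde g$, and the lemma follows.
\end{proof}

\subsection{Comparison with the Model}
Consider a rectangle $[u_1,u_2]\times[-\delta,0]$ and a parameter $a\geq1$ such that
\begin{equation}\label{regime}
 -1\leq u_2\leq-a^{-1/2},\qquad a^2\delta\geq1,\qquad \eps:=(1+|u_1|)\,a^3\delta^2\to0 .
\end{equation}
In particular $\delta/|u|\leq a\delta\leq a^3\delta^2\to0$, so $r\sim|u|$. A solution $\bar\varphi$ is a \emph{background} on this rectangle if there are a piecewise constant unit vector $e(u)$ and piecewise continuous functions $0\leq x(u),y(u)\lesssim a$ such that, for all $k$,
\begin{equation}\label{background}
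 \|\bar X-xe\|_k+\|\bar Y-ye\|_k\lesssim1,\qquad|\bar\cA(u,-\delta)|\lesssim a^3\delta^2 .
\end{equation}
With $R_0(u)=\bar R(u,-\delta)$, its model is \eqref{model} with
\[
 \cM(u)V=-xy\,R_0(V,e)e .
\]
This matrix is symmetric, it annihilates $e$, and it is non-negative because the curvature is non-positive.

\begin{proposition}\label{compare}
Let $\varphi^1,\varphi^2$ agree with a background $\bar\varphi$ for $v\leq-\delta$, and suppose that $|u_2|^{-\nu}\|(P^i-\bar P)(u_2)\|_k\to0$ for all $k$ and $i=1,2$. Put $p=P^1-P^2$, and let $k\geq1$.
\begin{itemize}
\item[(i)] For $u_1\leq u\leq u'\leq u_2$,
\[
 \|p(u)-U(u,u')p(u')\|_k\lesssim\eps\|p(u')\|_k .
\]
\item[(ii)] Suppose that $\varphi^2=\bar\varphi$, that $e$ is constant, that $\bar X,\bar Y$ are multiples of $e$, and that $\bar\cA=0$. Split $p=p^\parallel+p^\perp$ along and orthogonally to $e$. Then {\rm(i)} holds with $p^\perp$ in place of $p$, and
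\[
 \|p^\parallel(u)\|_k\lesssim\|p^\parallel(u_2)\|_k+|u_2|^{-\nu}\|p(u_2)\|_k^2 .
\]
\item[(iii)] In the situation of {\rm(ii)}, suppose that $\eps\lesssim\la^{-\eta}$ for a fixed $\eta>0$, and that for every fixed $K$ the interval $[u_1,u_2]$ contains $K$ non-overlapping intervals of strength $\la^{2\eta}\delta\omega^2$. Then $\|p^\perp(u_1)\|_k$ is negligible.
\end{itemize}
\end{proposition}
\begin{proof}
We make the bootstrap assumption $|u|^{-\nu}\|(P^i-\bar P)(u)\|_k\leq1$ for $i=1,2$. In this proof, $O(\cdot)$ refers to $\|\cdot\|_k$. By \eqref{difference} and \eqref{background}, $X^i=xe+O(1)$ and $Y^i=ye+O(1)$. Since $\partial_vR=(\nabla R)(X)$ and $R(e,e)=0$, \eqref{norms} gives
\[
 |R^i-R_0|_k\lesssim a\delta,\qquad|\cA^i|_k\lesssim a^3\delta^2,\qquad\big|(r/|u|)^{\pm\nu}-1\big|_k\lesssim a\delta .
\]
By \eqref{difference}, \eqref{develop} and the same equation for $\partial_vR$,
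\[
 |u|^\nu Y^{12}=O(a\delta\|p\|_k),\qquad|u|^\nu R^{12}=O(\delta\|p\|_k).
\]
We insert these bounds in the formula for $\cA^{12}$ and use $a^2\delta\geq1$. This gives
\begin{equation}\label{A12}
 |u|^\nu\cA^{12}=y\,R_0(Ip,e)+O(a^2\delta^2\|p\|_k).
\end{equation}
Multiplication by $X^2=xe+O(1)$ yields $-\cA^{12}P^2=\cM Ip+O(a^3\delta^2\|p\|_k)$. The other two terms of $\partial_up$ in \eqref{difference} are $O(a^3\delta^2\|p\|_k)$, because $\delta/u^2\leq a\delta$. Therefore
\[
 \partial_up=\cM Ip+O(a^3\delta^2\|p\|_k).
\]
All terms are flat and $U$ is a contraction, so Duhamel's formula gives (i). Applied to the pairs $(\varphi^i,\bar\varphi)$, (i) improves the bootstrap assumption.

In case (ii),
\[
 \cA^1=I\big[R^1(X^{1\perp},Y^1)+R^1(X^{1\parallel},Y^{1\perp})\big],
\]
with $X^{1\perp}=r^{-\nu}p^\perp$ and $Y^{1\perp}=r^{-\nu}I(\frac\nu rp^\perp)$. So \eqref{A12} holds with $p^\perp$ in place of $p$. We project the equation $\partial_up=-\frac\nu rI(\frac\nu rp)-\cA^1P^1$ onto $e^\perp$ and obtain (i) for $p^\perp$. Along $e$, antisymmetry gives
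\[
 -\langle\cA^1P^1,e\rangle=\langle p^\perp,\cA^1e\rangle=O(a\delta|u|^{-\nu}\|p\|_k^2).
\]
Gronwall's inequality now bounds $p^\parallel$.

In case (iii), by (ii) and Lemma \ref{absorb}, $p^\perp$ gains a factor $\la^{-\eta}$ on each of the $K$ intervals, at the cost of one derivative. Hence $\|p^\perp(u_1)\|_k\lesssim\la^{-K\eta}\|p(u_2)\|_{k+K}$ for every $K$.
\end{proof}

\begin{lemma}\label{strength}
Suppose that on an interval $J$ the vector $e$ is constant and $x\sim y\sim a_*$, where $a_*|J|\to\infty$ and $a_*\delta\to0$. Suppose that on the front, over $J$, the quantities $\bar Y-ye$, $\bar\cA$ and $\dist(\bar\varphi,c)$ are negligible, for some $c\in\cG$. If $|J|\leq1$, then $J$ has strength $a_*^2|J|$ with respect to $e$.
\end{lemma}
\begin{proof}
Cut $J$ into pieces $J_i$ with $\int_{J_i}y\,du=2\ell$, discarding a remainder. There are $\sim a_*|J|$ pieces, and $\mu_i\lesssim a_*$. On each piece the front and its frame are negligibly close to a geodesic segment of length $2\ell$ with a parallel frame. That segment is negligibly close to $c$. By (A1) and the bound on $\nabla R$, we have $-\int_{J_i}y\,R_0(\cdot,e)e\,du\geq(2\ell)^{-1}$ on $e^\perp$. The integrand is non-negative and $x\sim a_*$, so $\int_{J_i}\cM\,du\gtrsim a_*$ on $e^\perp$.
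\end{proof}

\subsection{Estimates for One Packet}
Let $\Phi_n$ be the wave map with axis curve $\beta_n$. By Lemma \ref{axis}, $\Phi_n=b_n(w_2)$ for $u\geq-1$, and $\Phi_n=c_n(w_1)$ for $v\leq-2/\la$. In both regions $\cA=0$. The next proposition covers the rest. It says that the shorter step along $c_n$ absorbs the transversal part of the wave of the fast step, and that the long step does not revive it.

\begin{proposition}\label{one packet}
For $\Phi_n$, put $p=P-r^\nu(\partial_vw_1)e_1$. On $\{-\la^{100}\leq u\leq-1,\ v\leq0\}$,
\begin{equation}\label{packet bound}
 |\partial_v^kp|\lesssim\la^{k-192},\qquad|\cA|\lesssim\la^{-192}.
\end{equation}
On the part of this region where $u\leq-4$, the quantities $\cA$, $\dist(\Phi_n,c_n)$ and $\partial_v^kp^\perp$ are negligible. Here $\perp$ refers to $e_1$.
\end{proposition}
\begin{proof}
It suffices to work in the slab of width $\delta=2/\la$. We take $\omega=\la$.

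\emph{The range $-4\leq u\leq-1$.} By \eqref{upper}, $c_n(w_1)$ is a background here, with $a=\la^{3/5}$, $e=e_1$, and $x,y$ the values of $\partial_vw_1,\partial_uw_1$ on the front. We have $\eps\lesssim\la^{-1/5}$ and $\|p(-1)\|_k\lesssim\la^{208-\nu}=\la^{-192}$. By \eqref{lower} and Lemma \ref{strength}, each fixed subinterval of $[-4,-3]$ has strength $\la^{6/5}\sim\la^{1/5}\delta\omega^2$. Proposition \ref{compare} and \eqref{A12} give \eqref{packet bound} in this range, and show that $p^\perp(-4)$ is negligible in every $C^k$. By \eqref{lower}, $\langle X,e_1\rangle>0$ on $u=-4$.

\emph{The range $-\la^{100}\leq u\leq-4$.} Let $\mathcal D=[-\la^{100},-4]\times[-\delta,0]$. By Lemma \ref{axis}(b), each covariant derivative of $\Phi_n$ is bounded on $\mathcal D$ by a power of $\la$. The image of the inner path first moves monotonically along $c_n$. It then follows a curve of length $\lesssim\la^{-2/5}$, whose velocity in a parallel frame is a positive multiple of $e_1$ up to a negligible error. Let $z_1,z_2$ be the end points of this path. Geodesics in $N$ minimize length, so by \eqref{develop} the excess $L_{\rm in}-\dist(z_1,z_2)$ is negligible. We draw two conclusions from Lemma \ref{length}.

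First, let $(u,v)\in\mathcal D$ and $z=\Phi_n(u,v)$. Applying the lemma to $[u,-4]\times[-\delta,v]$ gives $\dist(z_1,z)+\dist(z,z_2)\leq L_{\rm in}$. By comparison with a Euclidean triangle, $z$ is negligibly close to the segment $[z_1,z_2]$, and hence to $c_n$.

Second, $L_{\rm out}\geq\dist(z_1,z_2)$, so the double integral in the lemma is negligible. Since $|X\wedge Y|^2\leq2|X|^2|Y|^2(1-\cos\alpha)$, the function $|X\wedge Y|^2$ is negligible in $L^1(\mathcal D)$, and then pointwise by interpolation. Thus $\cA=I[R(X,Y)]$ is negligible, and so are its $v$-derivatives. Consequently
\[
 \partial_up=-\tfrac\nu rI\big(\tfrac\nu rp\big)+(\text{terms negligible in every }|\cdot|_k).
\]
The linear operator on the right acts componentwise, and its norm is $\lesssim\delta/u^2$. Gronwall's inequality carries the bounds for $p$ and $p^\perp$ from $u=-4$ to all of $\mathcal D$.
\end{proof}

From now on we use the parameters
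\begin{equation}\label{parameters}
 q=\la^{-400},\qquad\omega=\la^4q^{-1}=\la^{404},\qquad\delta_0=\la^4q=\la^{-396},\qquad\delta_1=\la^{-376}.
\end{equation}
The next packet will be placed at the scale $q$. Its highest frequency will be $\omega$, and its precursor will be supported in $(-\delta_1,-\delta_0)$.

\begin{corollary}\label{amplifier}
For $\delta\in\{\delta_0,\delta_1\}$, $\Phi_n$ is a background on $[-\la,-1/\la]\times[-\delta,0]$, with $a=\la^{217}$ and $\eps\lesssim\la^{-100}$. Here $e=e_2$ for $u>-1$ and $e=e_1$ for $u\leq-1$. Moreover:
\begin{itemize}
\item[(a)] For each fixed subinterval $J$ of $[-4,-3]$, the interval $J/\la$ has strength $\la^{415}=\la^3\delta_0\omega^2$ with respect to $e_2$. Also $\int_{-1}^{-1/\la}|\cM|\,du\lesssim\la^{415}$.
\item[(b)] Each fixed subinterval of $[-7,-6]$ has strength $\la^{434}=\la^2\delta_1\omega^2$ with respect to $e_1$.
\end{itemize}
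\end{corollary}
\begin{proof}
Let $x,y$ be the values on the front of $\partial_vw_2,\partial_uw_2$ for $u>-1$, and of $\partial_vw_1,\partial_uw_1$ for $u\leq-1$. We have $\la^{-141}\leq a^3\delta^2\leq\la^{-101}$ and $(\omega\delta)^{1/2}\leq\la^{14}$. So \eqref{regime} holds, and \eqref{background} follows from \eqref{upper}, \eqref{packet bound}, \eqref{norms} and the formula for $Y^{12}$. The statements (a) and (b) follow from \eqref{upper}, \eqref{lower}, Proposition \ref{one packet} and Lemma \ref{strength}.
\end{proof}

\section{Existence of Singular Solutions}

In Sections \ref{sec precursor} and \ref{sec cancel} the slab is $[-\delta_1,0]$ unless stated otherwise, and $f=O(\mu)$ means $\|f\|_k\lesssim\mu$ for every $k$.

\subsection{The Effect of a Precursor}\label{sec precursor}
We identify $T_{o_n}N$ with $\R^m$ by the frame at $s=-1/\la$. For a smooth $\R^m$-valued function $f$ supported in $(-\delta_1,-\delta_0)$, define
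\begin{equation}\label{gamma f}
 \gamma_f(s)=
 \begin{cases}
 \beta_n(s),& s\leq-\delta_1,\\[2pt]
 \exp_{o_n}\Big(\dfrac{f^{(\nu-1)}(s)}{\kappa\,(\nu-1)!}\Big),&-\delta_1\leq s\leq-\delta_0,\\[6pt]
 \beta_{n+1}(s/q),& s\geq-\delta_0 .
 \end{cases}
\end{equation}
Let $\varphi_f$ be the wave map with this axis curve, and let $p_f$ be the difference between the quantities $P$ of $\varphi_f$ and of $\Phi_n$.

For $u\geq-1/\la$, $\Phi_n$ is constant and $\varphi_0(u,v)=\Phi_{n+1}(u/q,v/q)$. If $-1/\la\leq u\leq-\delta_0$, then $-\la_{n+1}^{100}\leq u/q\leq-\la_{n+1}$. Hence, by \eqref{upper} and Proposition \ref{one packet}, $p_0(u)$ is supported in $[-5q,0]$ and
\begin{equation}\label{main pulse}
 |p_0(u)|_k\lesssim B:=\la^{868}q^{\nu-1},\qquad\text{where}\quad\delta_0^{-\nu}B=\la^{-332}.
\end{equation}
Moreover, up to a negligible error $p_0(u)$ is parallel to $\dot c_{n+1}(0)$, which is orthogonal to $e_2$. Since $(\omega q)^{1/2}B\leq q^{396}$, we obtain
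\begin{equation}\label{p0}
 p_0(-1/\la)=O(q^{396}),\qquad\|\langle p_0(-1/\la),e_2\rangle\|_k\ \text{ is negligible}.
\end{equation}

\begin{proposition}\label{precursor}
If $f,g=O(q^{700})$ are supported in $(-\delta_1,-\delta_0)$ and $f-g=O(\mu)$, then
\[
 (p_f-p_g)(-1/\la)=f-g+O(\la^{-1}\mu).
\]
\end{proposition}
\begin{proof}
We work in $u\geq-1/\la$, in normal coordinates at $o_n$. In these coordinates the nonlinearity $G$ is at least cubic.

\emph{The linear precursor.} Let $w_f$ be the linear wave with axis values $f^{(\nu-1)}/(\kappa(\nu-1)!)$. Integration by parts in \eqref{linear} gives
\begin{equation}\label{wf}
 r^\nu\partial_vw_f=f(v)+T_1f,\qquad r^\nu\partial_uw_f=\pm f(u)+T_2f,\qquad r^{\nu-1}w_f=T_3f,
\end{equation}
where $T_if=\int_0^1f(u+zr)\pi_i(z)\,dz$ for fixed polynomials $\pi_i$. Also
\begin{equation}\label{T}
 |\partial_v^kT_if|\lesssim\min(1,\delta_1/r)\,\omega^k|f|_k .
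\end{equation}

\emph{The nonlinear precursor.} Let $\phi_f=w_f+z_f$ be the wave map whose axis curve is the precursor alone. Use the variables $\omega t$ and $\omega r$. In them, $w_f$ and its first derivatives have $H^k(dt)$ norms $\lesssim\omega^{\nu-1}q^{700}\leq q^{296}$, and $w_f-w_g$ has norms $\lesssim\omega^{\nu-1}\mu$. On the range $r\leq1$, \eqref{sideways} bounds a solution with zero data, together with its first derivatives, by $C\omega^2$ times the source. Since $G$ is cubic and $\omega^2q^{592}\to0$, the contraction principle applies. It bounds $z_f-z_g$ and its first derivatives in $H^k(dt)$ by $C\omega^{\nu+1}q^{592}\mu\leq Cq^{186}\mu$. In the original variables, for $r\leq1$,
\begin{equation}\label{z}
 |z_f-z_g|_k+|\partial(z_f-z_g)|_k\lesssim q^{100}\mu .
\end{equation}
Here the equation is used to recover the higher $r$-derivatives. We need \eqref{z} only where $r\geq\omega^{-1}$. With $g=0$ it bounds $z_f$ itself.

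\emph{The crossing.} Write $\varphi_f=\phi_f+\psi_f$. Then $\psi_f=0$ for $v\leq-5q$. On $u=-\delta_0$ we have $\phi_f=0$, and $\psi_f=\varphi_0$ is independent of $f$. On the rectangle $[-1/\la,-\delta_0]\times[-5q,0]$ we have $r\sim|u|$. There we use the norms
\[
 [\psi]_k=\sup_u|u|^\nu\big(|\psi|_k+|\partial_u\psi|_k+|\partial_v\psi|_k\big).
\]
With $H=G(\phi_f+\psi_f)-G(\phi_f)$, the function $\psi=\psi_f$ solves
\[
 \partial_u(r^\nu\partial_v\psi)=-\nu r^{\nu-1}\partial_u\psi-r^\nu H,\qquad
 \partial_v(r^\nu\partial_u\psi)=\nu r^{\nu-1}\partial_v\psi-r^\nu H .
\]
Integrate the second equation from $v=-5q$ and insert the result in the first. Since $\int qu^{-2}du\leq1$, Gronwall's inequality gives
\[
 [\psi]_k\lesssim\big|r^\nu\partial_v\psi(-\delta_0)\big|_k+\sup_u|u|^\nu|H|_k .
\]
The first term is $\lesssim B$ by \eqref{main pulse}. By \eqref{wf}--\eqref{z}, $[\phi_f]_k\lesssim q^{700}\leq B$ and $[\phi_f-\phi_g]_k\lesssim\mu$. On a ball $[\phi]_k\lesssim B$, the map $G$ is Lipschitz from $[\,\cdot\,]_k$ to $\sup|u|^\nu|\cdot|_k$ with constant $\lesssim\delta_0^{-\nu}B=\la^{-332}$. A continuity argument in $u$ gives $[\psi_f]_k\lesssim B$. The same estimate for the difference, which has zero data, gives $[\psi_f-\psi_g]_k\lesssim\la^{-332}\mu$.

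\emph{The frame.} On $u=-1/\la$ we have $p_f=r^\nu\Pi^{-1}\partial_v\varphi_f$, where $\partial_v\Pi=-\Gamma(\varphi_f)(\partial_v\varphi_f,\Pi)$ and $\Pi(-\delta_1)=1$. Since $|\varphi_f|_k+|\partial_v\varphi_f|_k\lesssim\la^{-332}$, replacing $\Pi$ by $1$ changes $p_f-p_g$ by $\lesssim\la^{-332}\mu$. Altogether,
\[
 \big|(p_f-p_g)(-1/\la)-(f-g)\big|_k\lesssim(\la\delta_1+q^{100}+\la^{-332})\,\mu .
\]
Passing to $\|\cdot\|_k$ costs a factor $\la^{14}$, and the proposition follows.
\end{proof}

\subsection{Cancellation of the Incoming Wave}\label{sec cancel}

\begin{proposition}\label{cancel}
There are functions $f^{[n]}=O(q^{699})$, supported in $(-\delta_1,-\delta_0)$, such that $\sup_v|p_{f^{[n]}}(-\la,v)|$ is negligible.
\end{proposition}
\begin{proof}
If $f=O(q^{700})$, then $p_f(-1/\la)=O(q^{396})$ by \eqref{p0} and Proposition \ref{precursor}. Since $\la^\nu q^{396}\to0$, Proposition \ref{compare} applies to $\Phi_n$ and all such $\varphi_f$, with the background of Corollary \ref{amplifier}.

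\emph{The wave without a precursor.} Apply Proposition \ref{compare}(ii) and (iii) to $\varphi_0$ on $[-1,-1/\la]\times[-\delta_0,0]$, with $e=e_2$. By Corollary \ref{amplifier}(a), $p_0^\perp(-1)$ is negligible. By \eqref{p0}, $p_0^\parallel(-1)=O(\la^\nu q^{792})$. Proposition \ref{compare}(i) now gives
\begin{equation}\label{start}
 p_0(-6)=O(q^{700}).
\end{equation}

\emph{An approximate inverse.} Let $U_0=U(-1,-1/\la)$. We claim that for each flat scalar function $g=O(\mu)$ there is $h=O(\mu)$, supported in $(-\delta_1,-\delta_0)$, with
\begin{equation}\label{inverse}
 \langle U_0h,e_1\rangle=g+O(\la^{-1}\mu),
\end{equation}
provided that $g$ vanishes near $v=-\delta_1$. Write $\sqrt2\,e_1=e_2+e_3$, where $e_3\perp e_2$ is a unit vector. Use a cut-off to split $g=g_1+g_2$, with $g_1$ supported in $v\leq-2\delta_0$ and $g_2$ in $v\geq-3\delta_0$. Then $U_0(g_1e_2)=g_1e_2$. Apply Lemma \ref{advance} to $g_2e_3$ with $M=\la^{415}$. Since $\delta_0\omega^2/M=\la^{-3}$ and $M\delta_0^2/\delta_1=\la^{-1}$, it gives $h_2=O(\mu)$ with $U_0h_2=g_2e_3+O(\la^{-1}\mu)$. The function $h=\sqrt2\,(g_1e_2+h_2)$ satisfies \eqref{inverse}.

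\emph{Iteration.} Put $\sigma_j=-7+2^{-j}$ and $\mu_j=\la^{-j}q^{700}$. For each fixed $j$ we construct $f_j=O(q^{700})$, supported in $(-\delta_1,-\delta_0)$, such that
\[
 p_{f_j}(\sigma_j)=O(\mu_j).
\]
By \eqref{start} we can take $f_0=0$. Given $f_j$, let $g=\langle p_{f_j}(\sigma_j),e_1\rangle$. It vanishes near $v=-\delta_1$ by the domain of dependence. Take $h=O(\mu_j)$ as in \eqref{inverse} and set $f_{j+1}=f_j-h$. By Corollary \ref{amplifier}(b), Lemma \ref{absorb} and Proposition \ref{compare}(i) on $[\sigma_{j+1},\sigma_j]$,
\[
 p_{f_j}(\sigma_{j+1})=g\,e_1+O(\mu_{j+1}).
\]
Next use Proposition \ref{precursor}, Proposition \ref{compare}(i) for the pair $\varphi_{f_{j+1}},\varphi_{f_j}$, and Lemma \ref{absorb} on $[\sigma_{j+1},-1]$. They give
\begin{align*}
 (p_{f_{j+1}}-p_{f_j})(\sigma_{j+1})&=-U(\sigma_{j+1},-1)U_0h+O(\mu_{j+1})\\
 &=-\langle U_0h,e_1\rangle e_1+O(\mu_{j+1})=-g\,e_1+O(\mu_{j+1}).
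\end{align*}
Adding the last two formulas completes the induction. By Proposition \ref{compare}(i), we also have $p_{f_j}(-\la)=O(\mu_j)$.

\emph{Diagonal choice.} For each $j$ and all sufficiently large $n$, we have $\|f_j\|_j\leq q^{699}$ and $\sup|p_{f_j}(-\la)|\leq\la^{-j}$. Let $j(n)\to\infty$ so slowly that both inequalities hold with $j=j(n)$, and take $f^{[n]}=f_{j(n)}$.
\end{proof}

\subsection{Proof of Main Theorem 2}\label{sec limit}
Put $\rho_n=\la_n^{-400/3}$, so that $\rho_{n+1}=q\rho_n$. Fix a large $n_0$. Define $\gamma:(-\infty,0)\to N$ by running through the packets $\beta_n(s/\rho_n)$, $n\geq n_0$, and inserting between the $n$-th packet and the next the precursor of Proposition \ref{cancel}. Thus $\gamma$ is constant for $s\leq-5\rho_{n_0}$, and
\[
 \gamma(s)=\gamma_{f^{[n]}}(s/\rho_n)\qquad\text{for }-\la_n\rho_n\leq s\leq-\rho_{n+1}/\la_{n+1}.
\]
These formulas agree on the overlaps, because $\delta_0\rho_n=\la_{n+1}\rho_{n+1}$. Let $\gamma^n$ be the curve $\gamma$ stopped after the $n$-th packet, and let $\varphi^n$ be its wave map. Then $\varphi^{n+1}=\varphi^n$ for $v\leq-\tau$, where
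\[
 \tau=\delta_1\rho_n\leq\rho_n^3 .
\]
So $\varphi=\lim\varphi^n$ is a smooth wave map on $\{v<0\}$, constant for $v\leq-\frac12$. During the long step of the $n$-th packet, $|t|\sim\rho_n$ and the speed reaches $\gtrsim\la^{217}/\rho_n$. Since $\la^{217}\rho_n\to\infty$, \eqref{rate} holds.

It remains to prove smoothness up to $v=0$. Let $p$ be the difference between the quantities $P$ of $\varphi^{n+1}$ and $\varphi^n$, and let $u_*=-\la\rho_n$. For $u\geq u_*$ these two maps are rescalings of $\varphi_{f^{[n]}}$ and $\Phi_n$. Hence $\sup|p(u_*)|$ is negligible.

For $s\leq u_*$ the curve $\gamma$ consists of the earlier packets and precursors. Its speed there is $\lesssim\la_{n-1}^{217}/\rho_{n-1}=\la_{n-1}^{-183}/\rho_n$. On $u=u_*$, \eqref{upper} and \eqref{packet bound} give $|X|\lesssim\la^{217-\nu}/\rho_n$ for both maps. By Lemma \ref{axis}(a), both maps therefore satisfy
\[
 |X|,|Y|\leq\rho_n^{-1}\qquad\text{for }u\leq u_*,\ v\leq0 .
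\]
In the slab $-\tau\leq v\leq0$, $u\leq u_*$, we also have $r\sim|u|\geq\rho_n$. The term $\cA^1p$ in \eqref{difference} does not change $|p|$. So \eqref{difference} and \eqref{develop} give
\[
 \big|\partial_u|p|\big|\lesssim(\tau\rho_n^{-2}+\tau^2\rho_n^{-3})\sup_v|p|\lesssim\sup_v|p| .
\]
Fix $T\geq1$. By Gronwall's inequality and \eqref{develop}, $\dist(\varphi^{n+1},\varphi^n)$ is negligible on the rectangle $[-T,-1/T]\times[-1/(2T),0]$. In particular the images of this rectangle stay in a compact set, on which we use one fixed normal chart.

The curves $\gamma^n$ and $\gamma^{n+1}$ satisfy the hypothesis of Lemma \ref{axis}(b), with $\Lambda$ a fixed power of $\la$ and constants independent of $n$. By interpolation, $\varphi^{n+1}-\varphi^n$ is negligible in every $C^k$ on the rectangle. Hence $\varphi^n$ converges there in $C^\infty$. Since $T$ is arbitrary, Main Theorem 2 is proved.

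\subsection{Proof of Main Theorem 1}\label{sec last}
First, an admissible manifold is not globally regular in any dimension $d\geq801$. Regard the map of Main Theorem 2 as a wave map on $\R^{d+1}$ which is independent of the last $d-801$ variables. Its Cauchy data at $t=-1$ are smooth on the closed unit ball. Extend them, in a global normal chart, to smooth data which are trivial outside a compact set. By finite speed of propagation, a global smooth solution would equal $\varphi$ for $|x|<-t\leq1$. This contradicts \eqref{rate}.

Now let $N_0$ be closed and non-positively curved. If $N_0$ is flat, wave maps lift to linear waves and are global. Otherwise its universal cover has a non-flat irreducible de Rham factor $N$, which is totally geodesic. It suffices to find an admissible totally geodesic submanifold of $N$, since a wave map into it projects to a wave map into $N_0$ with the same speed.

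We use the rank rigidity theorem \cite{B-85,BS} and the theory of rank one axes \cite{B-82}; see \cite[Chapters III and IV]{B-95}. They give the following alternative for such a factor.
\begin{itemize}
\item[(1)] $N$ is a symmetric space of non-compact type.
\item[(2)] $N$ has a geodesic $c$ with no non-zero perpendicular parallel Jacobi field, and an isometry $h$ with $h(c(s))=c(s+T)$, $T>0$. On the sphere at infinity, $h^{\pm j}\xi\to c(\pm\infty)$ for all $\xi\neq c(\mp\infty)$, and the orbit of $c(+\infty)$ under the isometry group is dense.
\end{itemize}
In case (1), $N$ contains a totally geodesic plane of constant negative curvature, which is admissible. In case (2) we show that $N$ is admissible.

Choose an isometry $g$ with $\xi=g\,c(+\infty)\neq c(\pm\infty)$. The angle at $c(jT)$ between $\dot c$ and the ray to $\xi$ equals the angle at $c(0)$ between $\dot c$ and the ray to $h^{-j}\xi$. So it tends to $0$ as $j\to-\infty$ and to $\pi$ as $j\to+\infty$. Fix a segment $\Sigma$ of $c$ such that this angle is less than $\frac\pi4$ at one end and greater than $\frac\pi2$ at the other. Let $K$ be the closed unit neighborhood of $\Sigma$. Let $\cG$ consist of the rays from points of $K$ to $\xi$, and of their images under isometries.

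Every ray in $\cG$ is congruent to a ray $b$ from the compact set $g^{-1}K$ to $c(+\infty)$. The function $\dist(b(s),c)$ is convex and bounded, so it decreases to a limit. If the limit were positive, translating $b$ by $h^{-j}$ would produce a geodesic parallel to $c$. The flat strip theorem would then give a perpendicular parallel Jacobi field along $c$. So the limit is zero. By Dini's theorem these rays, and hence their tangent vectors, approach $c$ uniformly.

On parallel fields $V\perp\dot c$, the form $-\int_0^L\langle R(V,\dot c)\dot c,V\rangle$ is non-negative and increases with $L$. A field in its kernel for all $L$ satisfies $R(V,\dot c)\dot c=0$ on $[0,\infty)$. The space of such fields is mapped into itself by $h^{-1}$, hence onto itself, so they are parallel Jacobi fields along all of $c$ and must vanish. Thus the form is positive definite for some $L$. By periodicity and uniform convergence, (A1) holds on the rays $b$ for all large $s$. Since the integrand has a sign, it holds for all $s\geq0$ after enlarging $\ell$.

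Finally, for all large $j$, uniformly in $b$, the ray $b$ passes $C^1$-close to $h^j\Sigma$. By the intermediate value theorem it contains points of $h^jK$ at which the ray to $h^j\xi$ makes the angles $\frac\pi4$ and $\frac\pi2$ with $\dot b$. These rays belong to $\cG$, and such points occur along $b$ with bounded gaps. This proves (A2) for large $\ell$, and completes the proof of Main Theorem 1.

\end{document}
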